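\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}

\title{A short proof of an explicit sub-exponential estimate\\ for all triangle billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We show by an elementary counting argument that in every triangle the number $P_n$ of generalized diagonals with at most $n$ reflections satisfies $P_n\leq e^{Cn^{2/3}\ln^3 n}$. This contains Scheglov's estimate $P_n<Ce^{n^{\sqrt3-1+\epsilon}}$ for almost every triangle. The proof needs neither measure theory nor Diophantine estimates. It also applies to every polygon with $k$ sides, with $1-1/k$ in place of $2/3$.
\end{abstract}

\section{Introduction}

The complexity of a polygonal billiard can be measured by counting codes of orbits, periodic orbits or generalized diagonals. The last count controls the other two \cite{CHT}, and it is the one we work with.

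A \textsl{generalized diagonal} is an oriented orbit segment that starts and ends at vertices and meets no vertex in between. Sides of the polygon are not counted. Its \textsl{length} is the number of its reflections, and $P_n$ denotes the number of generalized diagonals of length at most $n$. The two classical results on $P_n$ are due to Katok \cite{K1} and Masur \cite{M1,M2}.

\begin{thm}[Katok] In every polygon $\ln P_n=o(n)$.
\end{thm}

\begin{thm}[Masur] If all angles are rational multiples of $\pi$, then for large $n$ the ratio $P_n/n^2$ stays between two positive constants.
\end{thm}

Katok's proof goes through entropy and gives no rate. In \cite{K2} he asked for an effective estimate, and predicted that the growth is always close to quadratic.

\begin{conj}[Katok] In every polygon $P_n=O(n^{2+\epsilon})$ for each $\epsilon>0$.
\end{conj}

The first explicit estimate for typical triangles was found by Scheglov \cite{S1}.

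\begin{thm}[Scheglov]\label{sch} For Lebesgue almost every triangle and every $\epsilon>0$ there is $C>0$ with $P_n<Ce^{n^{\sqrt3-1+\epsilon}}$ for all $n$.
\end{thm}

By a more delicate argument he later improved the bound to $Ce^{n^\epsilon}$, again for almost every triangle \cite{S2}. To our knowledge no explicit sub-exponential estimate has been available for all triangles. For arbitrary polygons the question is recorded as open in \cite{FT}.

Let us recall how Theorem \ref{sch} is proved in \cite{S1}. If $P_n$ grows fast, then some unfolded orbit passes very close to three vertices within a short time. These vertices span a triangle whose area is tiny but not zero, and this area is expressed by a trigonometric polynomial in the angles of the table. A theorem of Kaloshin and Rodnianski \cite{KR} and the Borel--Cantelli lemma exclude such small values for almost every table. This bounds $P_n$ along a subsequence, and a second round of the argument controls the gaps of the subsequence. The paper \cite{S2} also relies on \cite{KR}.

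We keep the indexed partitions of \cite{S1} and the idea of taking the area spanned by three vertices. Our observation is that it does not matter \textsl{how small} these areas are. What matters is \textsl{how many orders of magnitude} they occupy, and for every table the pigeonhole principle shows that they occupy few. This allows us to describe each generalized diagonal by a short list of times, and to count the lists.

\begin{thm}[Estimate for all triangles]\label{main} For every triangle there is $C>0$ such that $P_n\leq e^{Cn^{2/3}\ln^3 n}$ for all $n\geq2$.
\end{thm}

Since $2/3<\sqrt3-1$, Theorem \ref{sch} follows, with no exceptional set. We do not recover the better rate of \cite{S2} for typical triangles.

The proof of Theorem \ref{main} is self-contained, but two of its devices are familiar from other subjects. Recording only the moves into the smaller of two pieces is the idea behind heavy paths in trees \cite{ST}. Lemma \ref{lac} is a version of a lemma of Goemans from combinatorial optimization (see \cite{R,GGJ}), and we prove it by the classical count of distinct subset sums \cite{E}.

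\section{Indexed partitions}\label{part}

Fix a triangle $\Delta$ and a vertex $O$, and let $I$ be the open side opposite to $O$. We identify an orbit leaving $O$ with the point where it first hits $I$. A point of $I$ has \textsl{index} $j\geq1$ if its orbit is a generalized diagonal of length $j$. The two endpoints of $I$ are given index $0$. As in \cite{S1}, let $\xi_j$ be the collection of open intervals into which the points of index at most $j$ cut $I$.

\subsection{Unfolding}

Reflecting the table instead of the orbit \cite{KZ} turns the orbit into a ray from $O$ that passes through triangles $\Delta_0=\Delta,\Delta_1,\Delta_2,\ldots$ Let $e_j$ be the side through which the ray enters $\Delta_j$, and let $V_j$ be the vertex of $\Delta_j$ opposite to $e_j$. The following holds for all $j\geq 1$.

\begin{quote}
$(*)$ The rays through an interval $J\in\xi_{j-1}$ share the triangles $\Delta_0,\ldots,\Delta_j$. The interval $J$ contains at most one point of index $j$, and the corresponding unfolded diagonal is $OV_j$.
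\end{quote}

Indeed, the first assertion is clear for $j=1$. Suppose that it holds for $J\in\xi_{j-1}$. A ray through $J$ either hits $V_j$ or leaves $\Delta_j$ through one of the two sides at $V_j$, according to whether it passes to the left or to the right of $V_j$. This gives the second assertion for $j$ and the first for $j+1$.

\subsection{Coding by deviations}

Fix integers $n\geq2$ and $1\leq c\leq n$, and divide the positive integers into \textsl{blocks} $\{1,\ldots,c\}$, $\{c+1,\ldots,2c\},\ldots$

Suppose that $J\in\xi_{j-1}$ is cut into two pieces by a point of index $j$. Call an endpoint of $J$ \textsl{old} if its index precedes the block containing $j$. We declare one of the two pieces \textsl{preferred}:

\begin{enumerate}
\item[1)] if $J$ has an old endpoint, we prefer a piece adjacent to an old endpoint;
\item[2)] otherwise we prefer the longer piece.
\end{enumerate}

\noindent
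If both pieces qualify, we take the left one, for a fixed orientation of $I$.

\medskip\noindent
\textbf{Definition.} Let $x\in I$ have index $l\leq n$. For $1\leq j\leq l$ let $J_j$ be the interval of $\xi_{j-1}$ containing $x$. A time $j<l$ is a \textsl{deviation} of $x$ if $J_j$ is cut by a point of index $j$ and $x$ is not in the preferred piece. The deviation is of the \textsl{first} or the \textsl{second kind} according to which rule applies to this cut.

\begin{Lemma}\label{code} If every point of $I$ of index at most $n$ has at most $M$ deviations, then there are at most $n^{M+1}$ such points.
\end{Lemma}

\begin{proof} Assign to $x$ the set consisting of its deviations and its index $l$, which is the largest element. Starting from $J_1=I$, this set tells us which piece to take at each cut, so it determines $J_2,\ldots,J_l$. By $(*)$ it determines $x$. The number of non-empty subsets of $\{1,\ldots,n\}$ with at most $M+1$ elements is at most $n^{M+1}$.
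\end{proof}

\begin{Lemma}\label{first} A point of index at most $n$ has at most $2\lceil n/c\rceil$ deviations of the first kind.
\end{Lemma}

\begin{proof} At such a deviation the interval containing the point loses an old endpoint. An endpoint acquired during a block is not old in that block, so this happens at most twice per block.
\end{proof}

It remains to bound the number of deviations of the second kind. Each of them at least halves the interval, so we have to understand the possible lengths of the intervals to which rule 2) applies.

\section{Geometry of a cut}

Let $J\in\xi_{r-1}$ be cut by a point of index $r\leq n$, and suppose that rule 2) applies. Thus the indices $p,q<r$ of the endpoints of $J$ are positive and lie in the same block as $r$. Consider the common unfolding $\Delta_0,\ldots,\Delta_r$ of the rays through $J$. The endpoint of index $p$ lies in the same interval of $\xi_{p-1}$ as $J$, so by $(*)$ its diagonal is $OV_p$. In the same way the other endpoint corresponds to $OV_q$, and the cutting point to $OV_r$.

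Let $T$ be the triangle with apex $O$ and base $J$, and put
\[
w(J)=\operatorname{area}(T),\qquad S(J)=\operatorname{area}(V_pV_qV_r).
\]
Note that $w(J)$ is a fixed multiple of the length of $J$.

\begin{center}
\begin{tikzpicture}[scale=0.85]
\fill[black!15] (0,0)--(2,0.4)--(2,-0.267)--cycle;
\filldraw[fill=black!15] (6,1.2)--(7.5,-1)--(11,0.33)--cycle;
\draw (0,0)--(8.35,1.67);
\draw (0,0)--(8.74,-1.165);
\draw[dashed] (0,0)--(11,0.33);
\draw[very thick] (2,-0.267)--(2,0.4) node[above] {$J$};
\draw[thick] (8.8,-1.6)--(8.3,2) node[right] {$e_r$};
\fill (0,0) circle (2pt) node[left] {$O$};
\fill (6,1.2) circle (2pt) node[above] {$V_p$};
\fill (7.5,-1) circle (2pt) node[below] {$V_q$};
\fill (11,0.33) circle (2pt) node[right] {$V_r$};
\fill (6.68,0.2) circle (2pt) node[below left] {$X$};
\end{tikzpicture}

Figure 1. The shaded triangles have areas $w(J)$ and $S(J)$.
\end{center}

Let $d$ be the diameter of $\Delta$, let $h$ be its smallest altitude, and put $\rho=(n+1)d/h$.

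\begin{Lemma}\label{area} $w(J)/\rho\leq S(J)\leq\rho^2w(J)$.
\end{Lemma}

\begin{proof} The points $V_p,V_q,V_r$ are within distance $(n+1)d=\rho h$ of $O$, while $J$ is at distance at least $h$ from $O$. So the three points lie in the image of $T$ under the homothety with center $O$ and ratio $\rho$. This gives the upper bound.

Let $H$ be the closed half-plane that contains $O$ and is bounded by the line of $e_r$. A ray through $J$ crosses $e_{p+1}$ no later than $e_r$, hence at a point of $H$. As the ray tends to $OV_p$, this point tends to the endpoint $V_p$ of $e_{p+1}$. Therefore $V_p\in H$, and likewise $V_q\in H$. So the point $X$ where the segment $V_pV_q$ meets the ray $OV_r$ belongs to $H$. The distance from $V_r$ to $H$ is an altitude of $\Delta_r$, so $|XV_r|\geq h$ and $|OX|\leq|OV_r|\leq\rho h$. Since the triangle $OV_pV_q$ contains $T$,
\[
S(J)=\frac{|XV_r|}{|OX|}\operatorname{area}(OV_pV_q)\geq\frac{w(J)}{\rho}.\qedhere
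\]
\end{proof}

Let $\alpha,\beta$ be two angles of $\Delta$. Let $U_c$ be the set of numbers
\[
\tfrac12\,\ell\ell'\sin(a\alpha+b\beta),
\]
where $\ell,\ell'$ are side lengths of $\Delta$ and $a,b$ are integers with $|a|,|b|\leq c$. Then $|U_c|\leq6(2c+1)^2$.

\begin{Lemma}\label{trig} $S(J)$ is a sum of at most $c^2$ terms $\pm u$ with $u\in U_c$.
\end{Lemma}

\begin{proof} Since $p,q,r$ lie in one block, $V_p,V_q,V_r$ are vertices of a chain of at most $c$ consecutive triangles of the unfolding. Each of the vectors $V_p-V_r$ and $V_q-V_r$ is therefore a sum of at most $c$ side vectors of the chain.

Modulo $\pi$, the angle between two sides of one triangle is $0$, $\pm\alpha$, $\pm\beta$ or $\pm(\alpha+\beta)$. Consecutive triangles share a side, so the angle between any two sides of the chain is $a\alpha+b\beta$ modulo $\pi$, with $|a|,|b|\leq c$. Now expand $S(J)=\pm\frac12\det(V_p-V_r,V_q-V_r)$ by bilinearity.
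\end{proof}

\section{Complexity estimates}

\subsection{Triangles}

The next lemma takes the place of all Diophantine considerations. It assumes nothing about the arithmetic nature of $U$.

\begin{Lemma}\label{lac} Let $U$ be a finite set of real numbers. Let $s_1,\ldots,s_m$ be positive numbers, each a sum of at most $N$ terms $\pm u$ with $u\in U$. If $s_{i+1}\leq s_i/2$ for all $i<m$, then $m\leq|U|\log_2(2mN+1)$.
\end{Lemma}

\begin{proof} Each $s_i$ exceeds the sum of all the later ones, so the $2^m$ subset sums of $s_1,\ldots,s_m$ are distinct. Each of these sums is a combination of the elements of $U$ with integer coefficients in $[-mN,mN]$. Hence $2^m\leq(2mN+1)^{|U|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Take a point of $I$ of index at most $n$. Let $j_1<\ldots<j_m$ be its deviations of the second kind, so that $m\leq n$. Write $w_i=w(J_{j_i})$ and $S_i=S(J_{j_i})$. At each of these times the point falls into a piece of at most half the length, so $w_{i+1}\leq w_i/2$.

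Put $L=\lceil\log_2(2\rho^3)\rceil$. By Lemma \ref{area} all $S_i$ are positive, and for $i+L\leq m$
\[
S_{i+L}\leq\rho^2w_{i+L}\leq\rho^22^{-L}w_i\leq\rho^32^{-L}S_i\leq S_i/2.
\]
By Lemma \ref{trig} we may apply Lemma \ref{lac}, with $U=U_c$ and $N=c^2\leq n^2$, to the $\lceil m/L\rceil$ numbers $S_1,S_{1+L},S_{1+2L},\ldots$ This gives
\[
m\leq L\,|U_c|\log_2(2n^3+1).
\]
Together with Lemma \ref{first}, this shows that the total number of deviations is at most
\begin{equation}\label{M}
M=K\Bigl(\frac nc+|U_c|\ln^2n\Bigr),
\end{equation}
where $K$ depends only on $d/h$. Choose $c=\lceil n^{1/3}\rceil$. Since $|U_c|\leq6(2c+1)^2$, we get $M=O(n^{2/3}\ln^2n)$. Lemma \ref{code}, applied at each of the three vertices, yields
\[
P_n\leq3n^{M+1}\leq e^{Cn^{2/3}\ln^3n}.\qedhere
\]
\end{proof}

\subsection{Polygons}

To treat an arbitrary polygon we only have to enlarge the set $U_c$.

\begin{Theorem}[Estimate for all polygons] For every simple polygon with $k$ sides there is $C>0$ such that $P_n\leq e^{Cn^{1-1/k}\ln^3n}$ for all $n\geq2$.
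\end{Theorem}

\begin{proof} Cut the polygon into $k-2$ triangles by $k-3$ chords joining its vertices. Count both a reflection and a crossing of a chord as one \textsl{step}, and define indices by counting steps. An unfolded orbit again passes through a chain of triangles, entering a new one at each step. A generalized diagonal other than a chord starts inside one of the $3(k-2)$ corners of the triangles. Each of its straight pieces crosses each chord at most once, so a diagonal of length $l$ makes at most $(k-2)(l+1)$ steps. It is therefore enough to prove the bound for the diagonals that start in a given corner and make at most $n$ steps.

Section \ref{part} and Lemma \ref{area} do not use that the triangles of the chain are congruent. They hold as written, with $d$ the largest diameter and $h$ the smallest altitude of the $k-2$ triangles.

We turn to Lemma \ref{trig}. Let $\theta_1=0,\theta_2,\ldots,\theta_k$ be the directions of the sides of the polygon. Apply an isometry so that the chain of at most $c$ triangles starts in the original polygon. Every copy of the polygon visited by the chain is then the image of the original under a product of at most $c$ reflections in the original sides. The reflection in the $i$-th side acts on directions by $\phi\mapsto2\theta_i-\phi$. So, modulo $\pi$, any two sides of the chain make an angle
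\[
\psi=\pm\phi\pm\phi'+2(a_2\theta_2+\ldots+a_k\theta_k),\qquad a_i\in\mathbb Z,\quad|a_i|\leq2c,
\]
where $\phi,\phi'$ are directions of sides or chords of the original polygon. Thus Lemma \ref{trig} holds with $U_c$ the set of all numbers $\frac12\ell\ell'\sin\psi$, where $\ell,\ell'$ are lengths of sides or chords. Now $|U_c|=O(c^{k-1})$.

The bound \eqref{M} follows as before. For $c=\lceil n^{1/k}\rceil$ it gives $M=O(n^{1-1/k}\ln^2n)$, and Lemma \ref{code} finishes the proof.
\end{proof}

\subsection{Periodic orbits}

Let $Per_n$ be the number of combinatorial types of periodic orbits with at most $n$ reflections. The estimate of $Per_n$ in \cite{S1} also extends to all triangles.

\begin{Theorem}[Periodic orbits] For every triangle there is $C>0$ such that $Per_n\leq e^{Cn^{2/3}\ln^3n}$ for all $n\geq2$.
\end{Theorem}

\begin{proof} Let $W_n$ be the number of sequences of $n$ sides that are hit consecutively by some orbit. By \cite[Theorem 1.1]{CHT}, in a convex polygon $W_n=N_0+\ldots+N_{n-1}$, where $N_j$ is the number of vertices plus the number of generalized diagonals with at most $j$ straight pieces. In a triangle this gives $W_n\leq n(P_n+3)$. The type of a periodic orbit is determined by the sides it hits during one period. So $Per_n\leq W_1+\ldots+W_n\leq n^2(P_n+3)$, and Theorem \ref{main} applies.
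\end{proof}

\end{document}
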